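\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}
\newcommand{\Cc}{\mathcal C}\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}\newcommand{\Hc}{\mathcal H}
\newcommand{\Ic}{\mathcal I}\newcommand{\Lc}{\mathcal L}
\newcommand{\M}{\mathcal M}\newcommand{\Oc}{\mathcal O}
\newcommand{\Rc}{\mathcal R}\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}\newcommand{\Zc}{\mathcal Z}
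\newcommand{\eps}{\varepsilon}\newcommand{\de}{\delta}
\newcommand{\om}{\omega}\newcommand{\mm}{\mathbf m}
\newcommand{\Lip}{\operatorname{Lip}}\newcommand{\sym}{\mathrm{sym}}

\title[Almost periodic solutions on the sphere]{Almost periodic solutions with Sobolev data for the Klein Gordon equation on $\Sp^d$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known KAM tori of full dimension for dispersive PDEs live in flat geometries, and their amplitudes decay faster than any power. We treat the nonlinear Klein Gordon equation on the sphere $\Sp^d$, with a small random smoothing operator commuting with the Laplacian as external parameter. For every small initial datum in a Sobolev space of high order, we prove that with probability close to one the solution is global and almost periodic. In particular we obtain invariant tori of full dimension on which the energy of the $j$-th eigenspace decays like a power of $j$. The same abstract theorem covers Zoll manifolds and the beam equation on $\T^d$.
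\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

KAM theory provides many quasi-periodic solutions of nonlinear PDEs in several space dimensions: see \cite{EK} for the torus, \cite{BCP} for homogeneous spaces and \cite{GP} for linearly stable solutions on the sphere. But a typical solution of the linearized equation excites all the modes, and is only almost periodic. For general small Sobolev data on the sphere, the reference result is that of \cite{BDGS}: for almost every mass, solutions of size $\eps$ remain small for a time $\eps^{-n}$, provided the Sobolev index is large in terms of $n$.

Almost periodic solutions were first obtained by Bourgain \cite{B96} and P\"oschel \cite{P}, with very fast decaying amplitudes. Bourgain \cite{B05} then built tori of full dimension with Gevrey decay for the Schr\"odinger equation on the circle with a convolution potential; see also \cite{BMP21}, and \cite{CY} for the wave equation. The decay was lowered to $e^{-\log^{c}|n|}$, $c>2$, in \cite{C} on the circle and in \cite{CWW} on $\T^d$. Tori of infinite dimension on the circle without external parameters are constructed in \cite{BGR,BP}. The result closest to ours is \cite{BCGP}: on the circle, for most convolution potentials, a set of small Gevrey data of large measure gives almost periodic solutions.

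Kuksin \cite[Problem 7.1]{K} asked what happens to tori of full dimension whose actions decay like a power. The Sobolev tori of \cite{BMP23} are supported on a sparse set of modes, and Tong and Li \cite{TL} recently showed that Bourgain's Diophantine condition alone does not imply persistence in the power regime. We know of no construction of tori of full dimension on a curved manifold, whatever the decay. Here we treat spheres of any dimension, in finite regularity and for a prescribed initial datum.

\medskip

Let us describe the two obstacles. The first is geometric. The multiplicities of the Laplacian are unbounded, and no conservation of momentum restricts the interactions inside an eigenspace. We use the idea of Gr\'ebert and Paturel \cite{GP}, which builds on \cite{DS}. Each eigenspace is kept as one block, matrices are measured by operator norms in a Sobolev scale, and the normal form is only block diagonal. As the nonlinearity gains one derivative, the high clusters shrink to the points of an arithmetic progression. Hence finitely many conditions control all the second Melnikov divisors, and the homological equation is solved with no loss of regularity, at the cost of a fixed power of the small divisor threshold. To apply this to a solution that excites every mode, we write the whole equation as $\dot v=iM(v)v$, where the matrix $M(v)$ acts on a high Sobolev space but depends only on a lower norm of $v$.

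The second obstacle is arithmetic. With a power decay, a Diophantine condition costs a fixed number of derivatives at each KAM step. We do not impose one. We measure the Taylor coefficients of $M$ in $\ell^p$, for a small $p>0$, and at each step we reveal a few more digits of the random parameter. If each monomial is resonant with conditional probability at most $\de^2$, then by Markov's inequality the resonant monomials carry at most a fraction $\de$ of the sum of the $p$-th powers, except with probability $\de$. Thus their norm is smaller by a factor $\de^{1/p}$. For $p$ small this beats the fixed power lost in the homological equation, and the resonant terms can be left in the remainder. Fractional moments are classical in localization theory \cite{AM}, and they serve in \cite{TL} to estimate one normal form step. We also borrow from \cite{B05} the use of the action deviations as additional variables, and from \cite{P} the progressive opening of the modes.

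\medskip

We turn to the statement. For $j\ge1$, let $E_j\subset L^2(\Sp^d,\R)$ be the space of spherical harmonics of degree $j-1$, and $\Pi_j$ the projection on it. We use the norms $\|u\|_r^2=\sum_jj^{2r}\|\Pi_ju\|_{L^2}^2$. Fix $\kappa>d$, $\beta>0$, and any orthonormal basis of each $E_j$. Let
\begin{equation}\label{rho}
\rho=\bigoplus_{j\ge1}\rho_j,
\end{equation}
where $\rho_j$ is a real symmetric matrix on $E_j$. All the entries on and above the diagonals are independent, and those of $\rho_j$ are uniform in $[-\beta j^{-\kappa},\beta j^{-\kappa}]$. We denote this probability space by $(\D,\PP)$. So $\rho$ is a harmonic multiplier in a random basis of spherical harmonics, and it can be taken as small and as smoothing as we wish.

Let $m>0$. Let $g(x,u)$ be smooth on $\Sp^d\times\{u\in\mathbb C:|u|<c\}$ for some $c>0$, holomorphic in $u$, real for real $u$, with $g=\partial_ug=0$ at $u=0$. We consider
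\begin{equation}\label{KG}
(\partial_t^2-\Delta+m+\rho)u+g(x,u)=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).
\end{equation}
We set $\|(u_0,u_1)\|_{(s)}=\|u_0\|_{s+1/2}+\|u_1\|_{s-1/2}$, and we identify a real solution with
\begin{equation}\label{psi}
\psi=\Lambda^{1/2}u-i\Lambda^{-1/2}\partial_tu,
\end{equation}
where $\Lambda=(-\Delta+m+\rho)^{1/2}$. The initial value of $\psi$ is denoted by $\psi_0$.

\begin{theorem}\label{thmKG}
Let $d\ge1$, $\kappa>d$, and let $\beta$ be small in terms of $m$ and $d$. There are $s_*$ and $\alpha>0$, depending only on $d$ and $\kappa$, such that the following holds for $s\ge s_*$ and $\eps$ small enough (depending on $d,\kappa,\beta,m,s,g$).

For every real datum with $\|(u_0,u_1)\|_{(s)}\le\eps$ there is a Borel set $\D'\subset\D$ with $\PP(\D\setminus\D')\le\eps^\alpha$ such that, for each $\rho\in\D'$, one can find an orthonormal basis $(e_a)_{a\in\N}$ made of vectors of the spaces $E_j$, rationally independent frequencies $\om=(\om_a)_{a\in\N}$ and a map $U:\T^\N\to H^s$, continuous for the product topology, with these properties.
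\begin{itemize}
\item[(i)] For all $\theta$, the function $t\mapsto U(\theta+t\om)$ is a global solution, and $U(0)=\psi_0$. In particular the solution with datum $(u_0,u_1)$ is global and almost periodic in $H^s$.
\item[(ii)] For all $\theta$,
$$\Big\|U(\theta)-\sum_ae^{i\theta_a}\langle\psi_0,e_a\rangle e_a\Big\|_{s+1}\le\eps^{1+\alpha}.$$
\item[(iii)] If $\|\Pi_j(u_0,u_1)\|_{(s)}\ge\eps^{1+\alpha}/j$ whenever $E_j\neq\{0\}$, then $U$ is injective. Its image is then an invariant torus with one angle for each mode.
\end{itemize}
\end{theorem}

Take for instance $\|\Pi_j(u_0,u_1)\|_{(s)}=\eps/(2j)$. We get a torus of full dimension on which, by (ii), $\|\Pi_j\psi\|_{L^2}^2\asymp\eps^2j^{-2s-2}$. This answers Kuksin's question for \eqref{KG}, the actions being summed over each eigenspace.

The theorem also describes typical data. Draw the datum from any Borel probability measure on the ball of radius $\eps$. The pairs ($\rho$, datum) giving a small global almost periodic solution form a Borel set, since the flow is continuous and Bohr's definition can be tested on rational times. By Fubini's theorem, for $\rho$ outside a set of measure $\eps^{\alpha/2}$, the solution is global and almost periodic with probability at least $1-\eps^{\alpha/2}$.

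The value of $s_*$ given by the proof is very large. The set $\D'$ and the basis $(e_a)$ depend on the datum. We use all the entries of $\rho_j$: the proof does not cover a multiplier which is diagonal in a fixed basis, nor the equation without external parameters.

Section 2 contains an abstract theorem, from which Theorem \ref{thmKG} is derived in Section 3. In Section 4 we introduce the series and the systems on which the iteration runs. Section 5 is devoted to the homological equation and Section 6 to the iteration. Two measure estimates are proved in the Appendix.

\section{Setting and abstract theorem.}

\noindent{\bf Clusters and linear spaces.} Let $\Hc=\bigoplus_{j\ge1}E_j$ be a real Hilbert space of infinite dimension, with $0\le d_j=\dim E_j<\infty$. We denote by $\Hc^r$ the complex space with norm $\|u\|_r^2=\sum j^{2r}\|\Pi_ju\|^2$. An operator $B$ is \emph{block diagonal} if it preserves each $E_j$, and we then write $B_j$ for its restriction. We study
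\begin{equation}\label{abs}
\ddot u+(A^2+\rho)u+W(u)u=0.
\end{equation}

\noindent{\bf Hypothesis A1 -- Asymptotics.} The operator $A$ is real, symmetric and block diagonal. There are $c_0,d\ge1$, $\varsigma>0$ and $\varsigma'\in\R$ such that, with $\lambda_j=\varsigma j+\varsigma'$,
$$A\ge c_0^{-1},\qquad\|A_j-\lambda_j\|\le c_0/j,\qquad d_1+\dots+d_j\le c_0j^d.$$

\noindent{\bf Hypothesis A2 -- Paralinearization.} This depends on two numbers $s\ge\tau\ge1$. Put $s_0=s-\tau$. On a ball centered at $0$ in $\Hc^{s_0}$:
\begin{itemize}
\item[(a)] $W$ is holomorphic with values in $\Lc(\Hc^r)$, and bounded uniformly for $-\tau\le r\le s+1$. Moreover $W(0)=0$, and $W(u)$ is real for real $u$.
\item[(b)] $W=W^\sym+W'$, where $W^\sym(u)$ is symmetric for real $u$, and $W'$ is a bounded holomorphic map into $\Lc(\Hc^{-\tau},\Hc^0)$ with $W'(0)=0$.
\end{itemize}

\noindent{\bf The parameter.} We take $\rho$ as in \eqref{rho}, with $\kappa>d$ and $0<\beta\le1/(4c_0^3)$. We view $\D$ as a subset of the Banach space of bounded, real symmetric, block diagonal operators. On a fixed neighborhood of $\D$, the operator $\Lambda=(A^2+\rho)^{1/2}$ is well defined. By the holomorphic functional calculus, $j(\Lambda_j-\lambda_j)$ and $j^{\mp1/2}\Lambda_j^{\pm1/2}$ are bounded there uniformly in $j$, and so are their derivatives of any given order. Differentiating $\Lambda_j^2=A_j^2+\rho_j$, we see that the differential of $\rho_j\mapsto\Lambda_j$ has the inverse
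\begin{equation}\label{inv}
X\mapsto\Lambda_jX+X\Lambda_j,\qquad\text{of norm at most }Cj.
\end{equation}
We define $\psi$ by \eqref{psi}.

\begin{theorem}\label{main}
Given $d\ge1$ and $\kappa>d$, there are $\tau\ge d$ and $\alpha>0$ with the following property. Assume A1, and assume A2 for this $\tau$ and some $s\ge\tau$. Then for $\eps$ small enough the conclusions of Theorem \ref{thmKG} hold for \eqref{abs}, with $\Hc^s$ in place of $H^s$.
\end{theorem}

\section{Application to Klein Gordon on $\Sp^d$.}

Here $A=(-\Delta+m)^{1/2}$ acts on $E_j$ as the scalar
$$\sqrt{(j-1)(j+d-2)+m}=j+\tfrac{d-3}2+O(1/j),$$
and $d_j=O(j^{d-1})$. So A1 holds, and Theorem \ref{thmKG} follows from Theorem \ref{main} and the next lemma, with $s_*=3\tau+1$.

\begin{lemma}\label{para}
If $\tau\ge d$ and $s\ge3\tau+1$, then $g(x,u)=W(u)u$ for some $W$ satisfying A2.
\end{lemma}

\begin{proof}
We use Meyer's telescopic series \cite{M}. For $l\ge0$ let $\Delta_l=\sum_{2^l\le j<2^{l+1}}\Pi_j$ and $u_{<l}=\sum_{n<l}\Delta_nu$. Put
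$$h_l=\int_0^1\partial_ug(x,u_{<l}+t\Delta_lu)\,dt,\qquad W(u)=\sum_{l\ge0}h_l\Delta_l,\qquad W^\sym(u)=\partial_ug(x,u).$$
Then $W(u)u=g(x,u)$. Let $u$ be small in $H^{s_0}$. Since $H^\tau\subset L^\infty$, we have
$$\|(h_l-W^\sym)\Delta_lv\|_0\le C2^{-l(s_0-\tau)}2^{l\tau}\|v\|_{-\tau}\le C2^{-l}\|v\|_{-\tau}.$$
This gives (b). Multiplication by $W^\sym$ is bounded on the algebra $H^\tau$, hence on $H^{-\tau}$. So $W$ is bounded on $H^{-\tau}$.

Next we use the Moser estimates (see \cite[Chapter 13]{T}). For $r\ge s_0$, a smooth $F$, and $w$ small in $H^{s_0}$, they read
$$\|fh\|_r\le C(\|f\|_{s_0}\|h\|_r+\|f\|_r\|h\|_{s_0}),\qquad\|F(x,w)\|_r\le C(1+\|w\|_r).$$
They give $\|h_l\|_r\le C2^{l(r-s_0)}$ for $r=s_0$ and $r=s+2$. Therefore $\|h_l\Delta_lv\|_r\le C2^{lr}\|\Delta_lv\|_0$ for $r=0$ and $r=s+2$, and so
$$\|\Delta_n(h_l\Delta_lv)\|_{s+1}\le C2^{-|n-l|}\|\Delta_lv\|_{s+1}.$$
By Young's inequality, $W$ is bounded on $H^{s+1}$. Interpolation gives the other indices. Finally $W$ is holomorphic, being a strong limit of uniformly bounded holomorphic maps.
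\end{proof}

\begin{remark}
The proof of Lemma \ref{para} is valid on any closed manifold. On a Zoll manifold, whose geodesics are all closed with the same primitive length, the spectrum of $\sqrt{-\Delta}$ lies in a union of intervals $[\lambda_j-C/j,\lambda_j+C/j]$, with $\lambda_j$ as in A1 \cite{W,CdV}. With Weyl's law this gives A1. Hence Theorem \ref{thmKG} holds there, $E_j$ being the spectral subspace of the $j$-th cluster.
\end{remark}

\begin{remark}
Theorem \ref{main} also applies to $u_{tt}+(\Delta^2+m+\rho)u+g(x,u)=0$ on $\T^d$. Take $E_j=\ker(-\Delta-j+1)$. Then $A_j=j-1+O(1/j)$ and $\Hc^r=H^{2r}$, and the proof of Lemma \ref{para} is unchanged.
\end{remark}

\section{Power series and changes of variables.}

\subsection{Matrices and scales}
Let $Y_r=\Hc^r\times\Hc^r$. For $v=(v_+,v_-)$ put $Jv=(v_+,-v_-)$ and $\iota v=(v_-,v_+)$. We call $v$ \emph{physical} if $\iota v=\bar v$. An operator on $\Hc^r$ acts on both components. For $v=\eps^{-1}(\psi,\bar\psi)$, equation \eqref{abs} becomes
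\begin{equation}\label{M0}
\dot v=iM_0(v)v,\qquad M_0(v)=J\Lambda+\frac12\begin{pmatrix}1&1\\-1&-1\end{pmatrix}\Lambda^{-1/2}W(u)\Lambda^{-1/2},
\end{equation}
where $u=\frac\eps2\Lambda^{-1/2}(v_++v_-)$. We denote the initial value by $v^0(\rho)$. Replacing $W$ by $W^\sym$ defines $M_0^\sym$, and $JM_0^\sym(v)$ is symmetric for physical $v$.

Let $\M$ be the Banach algebra of regularizing operators, with norm
$$\sup_{-\tau\le r\le s}\|Q\|_{\Lc(Y_r,Y_{r+1})}.$$
For a block diagonal operator this norm is $\sup_jj\|Q_j\|$.

We shall choose, in this order, $q\ge d+14$, a small $p>0$, and a small $\de_0>0$. We set
\begin{equation}\label{expo}
\chi=18d+14,\qquad\tau=4/p^2,\qquad\text{and we require }1/p\ge3\chi q+1.
\end{equation}
A step of the iteration is labelled by $\de\le\de_0$ and $1\le N\le\de^{-p/2}$. We put
$$\eta=\de^q,\qquad\sigma=\de^{p/2},\qquad\mu=\de^{-d-14}N^{-\tau},\qquad\ell=(\sigma_0-\sigma)^{1/p}\le\de_0^{1/2},$$
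where $\sigma_0=\de_0^{p/2}$. The next step is labelled by
$$\de_+=\de^\chi,\qquad N_+=\de^{-p},$$
and its quantities carry the index $+$. By \eqref{expo},
\begin{equation}\label{gain}
(N/N_+)^\tau\le\de^{2/p},\qquad\mu_+N^\tau\le\de^{1/p}\le\de\eta_+^3,\qquad\ell_+^p\ge\ell^p+\de^p.
\end{equation}

Constants $C$ may depend on $p,q,s$ and on the equation. They do not depend on $\de_0,\de,N$, on the modes or on the datum. We write $X\lesssim Y$ when $X\le\de^{-c}Y$ with $c$ \emph{depending only on $d$}; for $\de_0$ small this absorbs the constants $C$. The symbol is used finitely many times, and we fix $q$ so large that each time
\begin{equation}\label{conv}
X\lesssim\eta\quad\text{implies}\quad X\le\de^3.
\end{equation}
We write $N_+^{O(1)}$ for $CN_+^c$ with $c$ depending only on $d$ and $\kappa$. We fix $p$ so small that the finitely many such factors below are at most $\de^{-1/2}$. Finally $\de_0$ is taken small enough.

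\subsection{Cells and series}
For each $j$, bisect the range of every entry of $\rho_j$ until the pieces have length at most $\de/(2d_j)$. A product of such pieces is a \emph{$\de$-cell}. Since $\kappa>d$, there are finitely many $\de$-cells. Each has diameter at most $\de/2$, and its sides in the block $j$ are at least $C^{-1}\de j^{-\kappa}$. The \emph{ball} $\B$ of a $\de$-cell is the open ball of radius $\de$ around its center. For $\de'\le\de/2$, the $\de'$-cells refine the $\de$-cells, and the corresponding balls are nested.

For a function on $\B$ with values in a Banach space, we use the $C^{1,1}$ norm
$$|h|=\sup\|h\|+\sup\|Dh\|+\tfrac12\Lip(Dh).$$
It is submultiplicative. We write $|h|_r$ when the values are in $Y_r$. Thus $|v^0|_s\le C$.

Consider finitely many variables $x_i$ with radii $R_i$. They are scalar, except one, called $\zeta$, which belongs to a closed subspace of $Y_{s_0}$. A \emph{series} is a sum $h=\sum_\mm h_\mm x^\mm$. The coefficient $h_\mm$ is a $C^{1,1}$ function of $\rho\in\B$ with values in the symmetric multilinear maps of degree $\mm_\zeta$ in $\zeta$. We set
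$$\|h\|=\Big(\sum_\mm\big(|h_\mm|R^\mm\big)^p\Big)^{1/p}.$$
Then $\|h-h'\|^p$ is a complete distance. As $p\le1$, a series defines a holomorphic function, bounded by $\|h\|$, on the polydisc of radii $R$. Unless otherwise stated, series of operators are measured in $\M$.

\begin{lemma}\label{series}
Let $\Phi=(\Phi_i)$, $\Phi'$ and $X$ be families of series, possibly in other variables.
\begin{itemize}
\item[(i)] $\|hh'\|\le\|h\|\|h'\|$ for any product of norm at most one.
\item[(ii)] If $\|\Phi_i\|\le R_i$, then $\|h\circ\Phi\|\le\|h\|$.
\item[(iii)] If $\|\Phi_i\|,\|\Phi_i'\|\le(1-b)R_i$ and $\|\Phi_i-\Phi_i'\|,\|X_i\|\le tR_i$, then
$$\|h\circ\Phi-h\circ\Phi'\|+\|Dh(\Phi)[X]\|\le Cb^{-1/p}t\|h\|.$$
\item[(iv)] If $h$ has degree at most $K$, and $X$ is a family in the variables of $h$ with $\|X_i\|\le tR_i$, then $\|Dh[X]\|\le K^{1/p}t\|h\|$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) and (ii), expand and use $(a+b)^p\le a^p+b^p$; symmetrizing a multilinear map does not increase its norm. In (iii), a monomial of degree $n$ gives $n$ terms, each of norm at most $t(1-b)^{n-1}|h_\mm|R^\mm$, and $n(1-b)^{p(n-1)}\le C/b$. In (iv), it gives $n\le K$ terms of norm at most $t|h_\mm|R^\mm$.
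\end{proof}

The lemma applies in particular to series of degree zero, that is, to evaluation at a point, which may depend on $\rho$.

\subsection{Normalized systems}
Suppose that real orthonormal bases of the $E_j$, $j<N$, have been chosen, independent of $\rho\in\B$. We denote their union by $(e_a)_{a\in\A}$ and put $w_a=j$ if $e_a\in E_j$. Let $\Pi=\sum_{j<N}\Pi_j$ and $\Pi^\perp=1-\Pi$. Suppose also given numbers
$$w_a^{-s}\le\varrho_a\le\de^{-1}w_a^{-s}\qquad(a\in\A)$$
and a physical \emph{marked point} $v^*\in C^{1,1}(\B,Y_s)$. The variables and their radii are
\begin{equation}\label{rad}
\begin{array}{lll}
z_{a,\pm}=\langle v_\pm,e_a\rangle&\text{with radius}&2(1+\sigma)\varrho_a,\\
y_a=z_{a,+}z_{a,-}-z^*_{a,+}z^*_{a,-}&\text{with radius}&\eta^2\varrho_a^2,\\
\zeta=\Pi^\perp v\in Y_{s_0}&\text{with radius}&\mu.
\end{array}
\end{equation}
In a series, $y$ is an independent variable. Inserting its value, we get a holomorphic function of $v$ on the open set $\Oc\subset Y_{s_0}$ where all the variables are smaller than their radii.

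A series of operators is \emph{even} (resp.\ \emph{odd}) if its coefficients are real and $Q(\iota v,y)=\iota Q(v,y)\iota$ (resp.\ $-\iota Q(v,y)\iota$). It is a \emph{phase} if it is diagonal, vanishes on $\Pi^\perp Y_0$, and has opposite entries at $(a,+)$ and $(a,-)$. We set
$$[P]=\max(\|P\|,\eta^{-2}\|\Pi P\|).$$
Let $X_Q$ be the vector field whose $(z,\zeta)$ components are those of $Qv$, and whose $y_a$ component is $z_{a,+}(Qv)_{a,-}+z_{a,-}(Qv)_{a,+}$. We write $\partial_Qh=Dh[X_Q]$. On $\Oc$ this is the derivative of $h$ in the direction $Q(v)v$.

\begin{definition}\label{def}
A \emph{normalized system} of order $(\de,N)$ on a $\de$-cell consists of the data above, of $M=\Omega+\Gamma+P$ with $\Gamma$ and $P$ odd, of an even series $\Psi$, and of a series $\E$ with values in $\Lc(Y_{-\tau},Y_0)$, subject to the following conditions.
\begin{itemize}
\item[(S1)] $\Omega=J\bigoplus_j\Omega_j(\rho)$ with real matrices $\Omega_j$. For $j\ge N$, $|\Omega_j-\Lambda_j|\le\ell/j$. For $a\in\A$, $\Omega_{w_a}e_a=\om_ae_a$ with
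$$|\om_a|\le\de^{-1},\qquad\Lip\big(\om_a-\langle\Lambda e_a,e_a\rangle\big)\le(2\sigma_0-\sigma)/w_a.$$
\item[(S2)] $\Gamma$ is a phase, $\|\Gamma\|\le\eta$ and $[P]\le\eta$.
\item[(S3)] $|z^*_{a,\pm}|\le(1-\sigma)\varrho_a$ and $|\Pi^\perp(v^*-v^0)|_{s+1}\le\ell$.
\item[(S4)] The map $\Theta(v)=\Psi(v)v$ sends $\Oc$ into the domain of $M_0$, and $\Theta(v^*)=v^0$. On $\Oc\cap Y_s$,
\begin{equation}\label{conj}
D\Theta[Mv]=M_0(\Theta)\Theta,\qquad\partial_M\Psi+\Psi M=M_0^\sym(\Theta)\Psi+\E.
\end{equation}
\item[(S5)] $\|\Psi-1\|\le\de^{-1}$, $\|(\Psi-1)\Pi^\perp\|\le\ell$, $\|\E\|\le\de^{-1}N^\tau$ and $\|\E\Pi^\perp\|\le\eta N^{\tau-1}$.
\end{itemize}
\end{definition}

The first identity in \eqref{conj} conjugates $\dot v=iM(v)v$ to \eqref{M0}. Our changes of variables are not symplectic, and the second identity records what remains of the Hamiltonian structure.

During a step we also use \emph{extended variables}, once bases of the $E_j$, $N\le j<N_+$, have been chosen. Let $\A_+$ be the enlarged set of modes and $\Pi_+=\sum_{j<N_+}\Pi_j$. We keep $z_{a,\pm}$ and $y_a$ for $a\in\A$, and we replace $\zeta$ by
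\begin{equation}\label{radext}
\begin{array}{lll}
z_{a,\pm},\ a\in\A_+\setminus\A,&\text{with radius}&2(1+\sigma)\de^{-7}N^{-\tau}w_a^{-s_0},\\
\zeta=\Pi_+^\perp v&\text{with radius}&N^{-\tau}.
\end{array}
\end{equation}
The new modes have no variable $y_a$ yet. Phases and the norm $[\,\cdot\,]$ still refer to $\Pi$.

\begin{lemma}\label{field}
Use either set of variables, with radii possibly multiplied by a factor in $[\frac12,1]$. If $Q=\Gamma+P$ and $\Gamma$ is a phase, then $\|(X_Q)_i\|\lesssim(\|\Gamma\|+[P])R_i$ for all $i$.
\end{lemma}

\begin{proof}
There are at most $CN_+^d$ scalar variables, and $N_+^{d/p}=\de^{-d}$. Hence the series $\Pi v$ has norm $\lesssim1$ in $Y_s$, and $\Pi^\perp v$ has norm $\lesssim N^{-\tau}$ in $Y_{s_0}$. Since $Q$ acts on both spaces,
$$\|(Qv)_{a,\pm}\|\lesssim\|Q\|(w_a^{-s}+N^{-\tau}w_a^{-s_0}),\qquad\|\Pi^\perp Qv\|_{s_0}\lesssim\|Q\|N^{-\tau}.$$
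This is the claim for $z$ and $\zeta$. In the $y_a$ component the phase cancels and only $\Pi P$ contributes, which gives the factor $\eta^2$.
\end{proof}

Let $\Psi'$ be even and independent of $\zeta$. It defines the substitution
\begin{equation}\label{Phi}
\Phi:\quad v\mapsto\Psi'v,\qquad y_a\mapsto y_a+(\Psi'v)_{a,+}(\Psi'v)_{a,-}-z_{a,+}z_{a,-},
\end{equation}
which preserves $z_{a,+}z_{a,-}-y_a$ and the physical points. We say that $\Psi'$ \emph{transforms $M$ into $M'$} if
\begin{equation}\label{transf}
\partial_{M'}\Psi'+\Psi'M'=(M\circ\Phi)\Psi'.
\end{equation}
By the chain rule, \eqref{conj} then holds for $M'$, after the replacement
\begin{equation}\label{update}
\Psi\to(\Psi\circ\Phi)\Psi',\qquad\E\to(\E\circ\Phi)\Psi'.
\end{equation}

\subsection{Opening new blocks}
Fix a normalized system on a $\de$-cell $\Cc$. We first show that its high blocks are almost similar to symmetric matrices.

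\begin{lemma}\label{symm}
For $j\ge N$ there are real symmetric matrices $G_j(\rho)$ and $H_j(\rho)$ on $E_j$ such that
$$|G_j-1|+|H_j-\Lambda_j|\le C\de_0^{1/2}/j,\qquad|\Omega_j-G_j^{-1/2}H_jG_j^{1/2}|\lesssim\eta/j.$$
\end{lemma}

\begin{proof}
For $\theta\in\T^\A$, let $x(\theta)$ be the physical point
\begin{equation}\label{torus}
z_{a,\pm}=e^{\pm i\theta_a}z^*_{a,\pm},\qquad y=0,\qquad\zeta=0.
\end{equation}
Let $V(\theta)$ be the restriction of $\Psi(x(\theta))$ to $E_j\times\{0\}$, seen as a map into $Y_0$. By (S5), it differs from the inclusion by at most $\ell/j$. The second identity in \eqref{conj} gives
$$-i\om\cdot\partial_\theta V+V\Omega_j=M_0^\sym V+V',$$
where $V'$ is the restriction of $\E-\Psi P-\partial_{\Gamma+P}\Psi$. The first term of $V'$ is at most $\eta N^{\tau-1}j^{-\tau}\le\eta/j$. The other two are $\lesssim\eta$ in $\M$, by Lemmas \ref{series} and \ref{field}. Hence $|V'|\lesssim\eta/j$.

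Multiply on the left by $V^*J$ and subtract the adjoint identity. Since $JM_0^\sym$ is symmetric, the matrix $G=V^*JV$ satisfies
$$-i\om\cdot\partial_\theta G+G\Omega_j-{}^t\Omega_jG=V^*JV'-V'^*JV.$$
Let $G_j$ be the real part of the average of $G$ over $\theta$. Then $|G_j-1|\le C\ell/j$ and $|G_j\Omega_j-{}^t\Omega_jG_j|\lesssim\eta/j$. So the antisymmetric part of $G_j^{1/2}\Omega_jG_j^{-1/2}$ is $\lesssim\eta/j$. We let $H_j$ be its symmetric part. The bound on $H_j-\Lambda_j$ follows from (S1) and $|\Omega_j-\lambda_j|\le C/j$.
\end{proof}

By \eqref{inv}, the differential of $H_j$ with respect to $\rho_j$ has an inverse of norm at most $Cj$. We apply Lemma \ref{gaps} to each block $N\le j<N_+$, the other blocks of $\rho$ being frozen. Outside a proportion $N_+^{O(1)}\de^2\le\de$ of $\Cc$, each of these $H_j$ has simple eigenvalues, separated by $2\de^3$.

We keep the $\de^4$-cells $\Cc'\subset\Cc$ which contain such a point. On the ball of $\Cc'$ the gaps are at least $\de^3$. Let $(e_a)$ be an orthonormal eigenbasis of $H_j$ at the center. Applying the Riesz projections to $e_a$ and normalizing, we obtain eigenvectors $e_a(\rho)$, with eigenvalues $\om_a(\rho)$, such that
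$$\sup\|e_a(\rho)-e_a\|\le C\de,\qquad\sup\|De_a(\rho)\|\le C\de^{-3},\qquad|e_a(\cdot)|\le C\de^{-6}.$$
Since $D\om_a=\langle DH_j\,e_a(\rho),e_a(\rho)\rangle$ and $C\de_0^{1/2}\le\sigma_0$, we get, for all $a\in\A_+$,
\begin{equation}\label{twist}
|\om_a|\le C\de^{-3},\qquad\Lip\big(\om_a-\langle\Lambda e_a,e_a\rangle\big)\le(2\sigma_0-\sigma)/w_a.
\end{equation}

Define $Te_a=G_j^{-1/2}e_a(\rho)$ on the new blocks, and $T=1$ on the others. Then
\begin{equation}\label{T}
|T_j^{\pm1}|\le C\de^{-6},\qquad\sup\|T_j-1\|\le C\de_0^{1/2}/j.
\end{equation}
In the extended variables, $\|\Pi^\perp Tv\|_{s_0}\le C\de^{-d-13}N^{-\tau}<\mu$. So Lemma \ref{series}(ii) applies to the substitution $v\mapsto Tv$.

We now replace $\Omega_j$ by $G_j^{-1/2}H_jG_j^{1/2}$ for all $j\ge N$, and add the difference to $P$. This does not change $M$ or $\Pi P$. Then we transform by $\Psi'=T$, using \eqref{update} and the marked point $T^{-1}v^*$. We keep the same letters and call the result the \emph{opened system}. Its matrix $\Omega$ is diagonal on $\A_+$, with entries $\pm\om_a$. Setting $\varrho_a=\de^{-7}w_a^{-s}$ for the new modes, we have
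\begin{equation}\label{opened}
\begin{gathered}
\|\Gamma\|+[P]\lesssim\eta,\qquad|z^*_{a,\pm}|\le(1-\sigma)\varrho_a\quad(a\in\A_+),\\
\|\Psi-1\|\le\de^{-8},\qquad\|\E\|\le\de^{-8}N^\tau,\qquad\|(\Psi-1)\Pi_+^\perp\|\le\ell.
\end{gathered}
\end{equation}

\section{Homological equation.}

In this section we work with the opened system, on the ball of one cell $\Cc'$. We put $\gamma=\de^{18d+9}$.

\subsection{The linear equation}
For a series independent of $\zeta$, let $\Lc S=\partial_\Omega S-[\Omega,S]$. On the coefficient of $x^\mm$ this operator acts by
$$S_\mm\mapsto(k(\mm)\cdot\om)S_\mm-\Omega S_\mm+S_\mm\Omega,$$
where $k(\mm)=(\mm_{a,+}-\mm_{a,-})_{a}\in\Z^{\A_+}$ is the \emph{charge} of the monomial.

Split $Y_0$ into \emph{pieces}: the coordinate lines $(a,\pm)$, $a\in\A_+$, and the spaces $E_j\times\{0\}$, $\{0\}\times E_j$, $j\ge N_+$. A line $i$ has the charge $c(i)$ of $z_i$, and the other pieces have charge $0$. On the component of $S_\mm$ going from a piece $i'$ to a piece $i$, the operator $\Lc$ is diagonalizable, with eigenvalues
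\begin{equation}\label{div}
k\cdot\om+\upsilon'-\upsilon,\qquad k=k(\mm)+c(i')-c(i).
\end{equation}
Here $\upsilon=0$ if $i$ is a line, and otherwise $\upsilon$ is an eigenvalue of $\pm H_j$; the same holds for $\upsilon'$ and $i'$. We call the component \emph{integrable} if $k=0$ and if $i,i'$ are either both lines or equal.

Let $\Tc$ be the projection on the monomials which do not contain $\zeta$ and have degree at most $N_+$. Let $\Ic$ be the projection on their integrable components. Choose an even smooth function $\vartheta$, equal to $1$ near $0$ and supported in $[-1,1]$. Put $h(t)=(1-\vartheta(t))/t$ and
$$\Sc=\gamma^{-1}h(\Lc/\gamma)(\Tc-\Ic),\qquad\Rc=\vartheta(\Lc/\gamma)(\Tc-\Ic),\qquad\Zc=\Ic+\Rc+(1-\Tc).$$

\begin{proposition}\label{homo}
We have $\Lc\Sc+\Zc=1$. The operators $\Sc,\Ic,\Rc,\Zc$ have norm $\lesssim1$, for $\|\cdot\|$ and for $[\,\cdot\,]$, and they preserve phases. The first maps odd series to even series, and the others preserve odd series.
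\end{proposition}

\begin{proof}
The identity holds on each component. If $k(\mm)=0$, then $\Ic$ keeps the diagonal components. Otherwise it keeps at most two entries. Hence $\Ic$ is bounded.

For the other operators we use the Fourier representation of \cite{BDM}, which plays here the role of Lemma A.3 of \cite{GP}. For $f=h$ or $f=\vartheta$, with a suitable normalization of $\hat f$,
$$f(\Lc/\gamma)S_\mm=\int_\R\hat f(t)\,e^{itk(\mm)\cdot\om/\gamma}\,e^{-it\Omega/\gamma}S_\mm e^{it\Omega/\gamma}\,dt,$$
the integral being strongly convergent. As $f$ and all its derivatives are in $L^2$, the function $(1+|t|)^2\hat f$ is integrable. The operator $e^{it\Omega}$ is block diagonal and has norm at most $2$, because the $H_j$ are symmetric and the $G_j$ are close to $1$. By Duhamel's formula and \eqref{twist}, its $C^{1,1}$ norm is $\lesssim(1+|t|)^2$. The same holds for $e^{itk(\mm)\cdot\om}$. More precisely, each derivative in $\rho$ of these exponentials costs one factor $\lesssim1+|t|$. Thus $|f(\Lc/\gamma)S_\mm|\lesssim|S_\mm|$.

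All our operators commute with left multiplication by $\Pi$, which gives the bound for $[\,\cdot\,]$. On a coefficient of a phase they act as scalars. Finally $\Lc$ is real and exchanges parities, $h$ is odd and $\vartheta$ is even.
\end{proof}

\subsection{The small divisors}
The first part of the next proof follows the verification of the second Melnikov condition in \cite[Lemma 3.1]{GP}. The difference is that we take no union over the monomials.

\begin{proposition}\label{markov}
Let $Q$ be a series on the ball of $\Cc'$. Outside a family of $\de_+$-cells which fills a proportion at most $\de$ of $\Cc'$, the restriction of $\Rc Q$ to the ball of a $\de_+$-cell has norm at most $\de^{1/p}\|\Rc Q\|$.
\end{proposition}

\begin{proof}
Fix $k\ne0$ with $\sum|k_a|\le N_++2$. By \eqref{twist}, $k\cdot\om$ has $C^{1,1}$ norm at most $\de^{-4}$. For $j<N_+$ put
$$X_j=j^{-1}\sum_{w_a=j}\operatorname{sign}(k_a)\,e_a\otimes e_a,\qquad\xi_j=\Lambda_jX_j+X_j\Lambda_j,$$
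where $\Lambda_j$ is evaluated at the center of $\Cc'$. Put $\xi_j=0$ for $j\ge N_+$. Then $\|\xi\|\le C$, and by \eqref{inv} and \eqref{twist},
\begin{equation}\label{trans}
D(k\cdot\om)[\xi]\ge\frac12\sum_a\frac{|k_a|}{w_a}\ge\frac1{2N_+}.
\end{equation}
For $j\ge N_+$, the matrix $\Lambda_j$ is constant in the direction $\xi$. So the ordered eigenvalues of $H_j$ move with speed at most $C\de_0^{1/2}/N_+$. Therefore each divisor \eqref{div}, and each function $k\cdot\om+\text{const}$, increases with speed at least $1/(4N_+)$. By Lemma \ref{level}, its modulus is at most $t$ on a proportion at most $\de^{-5}t$ of $\Cc'$.

Let $L=\de^{-9}$, and suppose that a divisor with this $k$ has modulus at most $2\gamma$.

\emph{High clusters.} Suppose that $\upsilon$ or $\upsilon'$ comes from a block $j\ge L$. Then the other has the same sign and comes from a block $j'\ge L/2$. Since $\|H_j-\lambda_j\|\le C/j$, the distance from $k\cdot\om$ to $\varsigma\Z$ is at most $C/L$. The oscillation of $k\cdot\om$ on $\Cc'$ is at most $1$, so this occurs on a proportion at most $C\de^{-5}/L=C\de^4$.

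\emph{Low clusters.} There remain at most $CL^{2d}$ divisors. They contribute a proportion at most $CL^{2d}\de^{-5}\gamma=C\de^4$.

If $k=0$, the divisors of a non-integrable component have modulus at least $\varsigma/2$, because $N_+$ is large.

Now fix a monomial $\mm$ kept by $\Tc$. Call a $\de_+$-cell \emph{$\mm$-resonant} if a divisor of a non-integrable component of $\mm$ has modulus at most $\gamma$ somewhere on its ball. Since $C\de^{-4}\de_+\le\gamma$, this divisor is then at most $2\gamma$ on the whole cell. Only $N_+^{O(1)}$ values of $k$ occur in \eqref{div}. Hence the $\mm$-resonant cells fill a proportion at most $\de^2$ of $\Cc'$. On the ball of any other cell, $(\Rc Q)_\mm$ vanishes identically.

Let $c_\mm=(|(\Rc Q)_\mm|R^\mm)^p$, computed on the ball of $\Cc'$. For a $\de_+$-cell $\Cc_+$, the $p$-th power of the restricted norm is at most
$$\sum_\mm c_\mm\mathbf 1_{\{\Cc_+\text{ is }\mm\text{-resonant}\}}.$$
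The mean of this sum over $\Cc_+\subset\Cc'$ is at most $\de^2\|\Rc Q\|^p$. We conclude by Markov's inequality.
\end{proof}

\subsection{Summing up}
We now remove all the nonresonant terms at once, on the whole ball of $\Cc'$. An elimination of this kind is also the first step of the renormalization in \cite{Ko}. Let $R$ be the radii of the extended variables and $R'=(1-\sigma/4)R$.

\begin{proposition}\label{NF}
There are an even series $\Psi'$, independent of $\zeta$, and an odd series $Q$, such that $\Psi'$ transforms $M$ into $\Omega+\Zc Q$. For the radii $R'$, and with $\Phi$ given by \eqref{Phi},
$$\|Q\|+\|\Psi'-1\|\lesssim\eta,\qquad\|\Phi_i-x_i\|\lesssim\eta R_i.$$
\end{proposition}

\begin{proof}
We look for $\Psi'=e^\phi(1+S)$ and $M'=\Omega+\Gamma'+P'$, where $\phi$ and $\Gamma'$ are phases. Phases commute with each other and with $\Omega$. Multiplying \eqref{transf} by $e^{-\phi}$ on the left, we see that it follows from
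\begin{align*}
\Lc\phi+\Gamma'&=\Gamma\circ\Phi-\partial_{\Gamma'+P'}\phi,\\
\Lc S+P'&=e^{-\phi}(P\circ\Phi)\Psi'+\Gamma'S-S\Gamma'-SP'-\partial_{\Gamma'+P'}S.
\end{align*}
We take as unknowns an odd phase $f$ and an odd series $F$, with radii $R'$, and we put
$$\phi=\Sc f,\qquad\Gamma'=\Zc f,\qquad S=\Sc F,\qquad P'=\Zc F.$$
The left hand sides are then $f$ and $F$. So we need a fixed point of the map $\mathcal F$ defined by the right hand sides. We use the norm $\max(\|f\|,[F])$, on the ball of radius $2^{1/p}\max(\|\Gamma\|,[P])\lesssim\eta$. Note that $\mathcal F(0)=(\Gamma,P)$.

In the formula for the $y_a$ component of $\Phi$, the factor $e^\phi$ cancels and only $\Pi S$ occurs. By Proposition \ref{homo} and the estimates in the proof of Lemma \ref{field}, each map $(f,F)\mapsto(\Phi_i-x_i)/R_i$ therefore has Lipschitz constant $\lesssim1$. In particular $\|\Phi_i-x_i\|\lesssim\eta R_i$. Since $\de^{3p}$ is much smaller than $\sigma$, \eqref{conv} gives $\|\Phi_i\|\le(1-\sigma/8)R_i$.

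Lemma \ref{series}(iii) now applies, with $b^{-1/p}\le C\de^{-1/2}$. Using also $[Q_1Q_2]\le[Q_1]\|Q_2\|$ and the fact that phases commute with $\Pi$, we find that $\Gamma\circ\Phi$ and $e^{-\phi}(P\circ\Phi)\Psi'$ have Lipschitz constants $\lesssim\eta$.

The other terms of $\mathcal F$ are bilinear in the unknowns, with norm $\lesssim1$. For the derivatives, this follows from Lemmas \ref{series}(iv) and \ref{field}, because $\phi$ and $S$ have degree at most $N_+$ and $N_+^{1/p}=\de^{-1}$.

Thus $\mathcal F$ has Lipschitz constant $\lesssim\eta$. It is a contraction of the ball, and we take $Q=f+F$ at its fixed point.
\end{proof}

\section{Proof of the abstract theorem.}

\subsection{The KAM step}

\begin{proposition}\label{step}
Consider a normalized system of order $(\de,N)$ on a cell $\Cc$. There is a family of $\de_+$-cells, filling a proportion at least $1-2\de$ of $\Cc$, on each of which the change of variables $v\mapsto T\Psi'(v)v$ gives a normalized system of order $(\de_+,N_+)$. Its marked point and its frequencies satisfy
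\begin{equation}\label{incr}
|v_+^*-T^{-1}v^*|_{s+1}\le\de^3,\qquad|\om_a^+-\om_a|\le\de^3/w_a\quad(a\in\A_+).
\end{equation}
\end{proposition}

\begin{proof}
We pass to the opened system on a cell $\Cc'$, apply Proposition \ref{NF}, and select the $\de_+$-cells by Proposition \ref{markov}. This discards a proportion at most $2\de$.

\smallskip\noindent\emph{Step 1: the marked point.} Let $x^*=(z^*,0,\zeta^*)$ be the marked point of the opened system. Its components have norm at most $R_i'/2$. By Lemma \ref{series}(iii), the map $x\mapsto x^*-(\Phi(x)-x)$ is a contraction on the set of physical $C^{1,1}$ points with $|x_i-x_i^*|\le R_i'/4$. Its fixed point $\tilde x=(\tilde z,\tilde y,\tilde\zeta)$ satisfies
\begin{equation}\label{shift}
\Phi(\tilde x)=x^*,\qquad|\tilde x_i-x_i^*|\le\de^3R_i.
\end{equation}
We take $(\tilde z,\tilde\zeta)$ as the new marked point $v^*_+$. It is the image of $(z^*,\zeta^*)$ by $\Psi'(\tilde x)^{-1}$, and $|(z^*,\zeta^*)|_s\lesssim1$. This gives the first estimate in \eqref{incr}, and (S3) follows.

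Put $I_a=\tilde z_{a,+}\tilde z_{a,-}$ and $y_a^+=z_{a,+}z_{a,-}-I_a$ for $a\in\A_+$. Since $\Phi$ preserves $z_{a,+}z_{a,-}-y_a$, we have $y_a=\tilde y_a+y_a^+$ for $a\in\A$. The functions $I_a$ and $\tilde y_a$ are real. For the radii \eqref{rad} of the next step,
\begin{equation}\label{recentre}
\|\tilde y_a+y_a^+\|\le\eta^2\varrho_a^2/4,\qquad\|I_a+y_a^+\|\le2\varrho_a^2.
\end{equation}
Thus each extended variable, written in the new variables, has norm at most $(1-\sigma/4)R_i'$. This rewriting increases no norm.

\smallskip\noindent\emph{Step 2: the remainder.} On the selected cells, $\|\Rc Q\|\le\de^{1/p}$. When the radii are reduced, a monomial of degree larger than $N_+$ gains a factor $(1-\sigma/4)^{N_+}\le\exp(-\de^{-p/2}/4)$. A monomial containing $\zeta$ gains a factor $2\mu_+N^\tau$. By \eqref{gain}, in the new variables,
\begin{equation}\label{rest}
\|\Rc Q+(1-\Tc)Q\|\le C\de\eta_+^3.
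\end{equation}

\smallskip\noindent\emph{Step 3: the integrable part.} Consider a term $c\,x^\mm$ of $\Ic Q$ in position $(i,i')$, where $i\ne i'$ are lines. Its charge is $c(i)-c(i')$, so $z_i$ divides $x^\mm$. We replace it by the term $c\,x^\mm z_{i'}/z_i$ in position $(i,i)$. This does not change the vector $(\Ic Q)v$.

With the new radii for $z$, the weight of the monomial is multiplied by $\varrho_{i'}/\varrho_i\lesssim(w_i/w_{i'})^s$, where a line inherits $w$ and $\varrho$ from its mode. On the other hand $|c|\,w_i(w_i/w_{i'})^s\le|Q_\mm|$, by the bound from $Y_s$ to $Y_{s+1}$. After all these replacements we therefore have an odd series $\mathcal N$ with $\|\mathcal N\|\lesssim\eta$.

The series $\mathcal N$ preserves each piece. Its monomials have charge zero, so it is a series in $y$ and in the products $z_{a,+}z_{a,-}$, which have radii at least $4\varrho_a^2$. These variables are invariant under $\iota$. Hence, by oddness, the $-$ part of $\mathcal N$ is the opposite of its $+$ part.

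We substitute $z_{a,+}z_{a,-}=I_a+y_a^+$ and $y_a=\tilde y_a+y_a^+$, and obtain a series $\mathcal N(y^+)$. By \eqref{recentre} and Lemma \ref{series},
$$|\mathcal N(0)|\lesssim\eta,\qquad\|\mathcal N-\mathcal N(0)\|\lesssim\eta\,\eta_+^2/\eta^2.$$
By \eqref{conv}, the last norm is at most $\de^3\eta_+$. We define
\begin{gather*}
\Omega_+=\Omega+\mathcal N(0),\qquad\Gamma_+=\Pi_+(\mathcal N-\mathcal N(0)),\\
P_+=\Pi_+^\perp(\mathcal N-\mathcal N(0))+\Rc Q+(1-\Tc)Q.
\end{gather*}
Then (S2) follows from \eqref{rest}. Condition (S1) and the second estimate in \eqref{incr} follow from \eqref{twist}, Lemma \ref{symm} and $\ell_+\ge\ell+\de$.

\smallskip\noindent\emph{Step 4: the conjugacy.} Let $\Psi_+$ and $\tilde\E$ be obtained from the opened system by \eqref{update}. By \eqref{opened} and \eqref{gain},
$$\|\Psi_+-1\|\le C\de^{-8}\le\de_+^{-1},\qquad\|(\Psi_+-1)\Pi_+^\perp\|^p\le\ell^p+\de^{3p}\le\ell_+^p,$$
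and $\|\tilde\E\|\le C\de^{-8}N^\tau\le\eta_+N_+^{\tau-1}$.

In Step 3 we changed the matrix by $\Xi=\mathcal N-\Ic Q$, computed before the substitution. We have $\Xi v=0$, $\Xi=\Xi\Pi_+$ and $\|\Xi\|\lesssim\eta$. So \eqref{conj} holds with $\E_+=\tilde\E+\Psi_+\Xi$. The added term vanishes on the range of $\Pi_+^\perp$, and its norm from $Y_{-\tau}$ to $Y_0$ is at most $N_+^\tau$. This proves (S4) and (S5).
\end{proof}

\subsection{Choice of the initial scale and iteration}
We take
$$\de_0=\eps^{1/(2q+1)},\qquad N_0=1,\qquad\alpha=\frac1{4(2q+1)},$$
so that $\eps^\alpha=\de_0^{1/4}$. Initially $\A$ is empty and the only variable is $\zeta=v$. On each $\de_0$-cell we put
$$\Omega=J\Lambda,\quad\Gamma=0,\quad P=M_0-J\Lambda,\quad\Psi=1,\quad\E=M_0-M_0^\sym,\quad v^*=v^0.$$
By Cauchy's estimate and polarization, the $n$-linear Taylor coefficients of $W$ and $W'$ have norm at most $C^n$, for $n\ge1$. Hence
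$$\|P\|+\|\E\|\le C\eps\de_0^{-d-14}\le\de_0^q.$$
So we have a normalized system of order $(\de_0,1)$. Applying Proposition \ref{step} repeatedly, we obtain the following.

\begin{lemma}
Let $\de_{\nu+1}=\de_\nu^\chi$ and $N_{\nu+1}=\de_\nu^{-p}$. There are sets $\D=\D_0\supset\D_1\supset\cdots$ such that $\D_\nu$ is a finite union of $\de_\nu$-cells, each carrying a normalized system of order $(\de_\nu,N_\nu)$. Consecutive systems are related as in Proposition \ref{step}. The Borel set $\D_\infty=\bigcap\D_\nu$ satisfies $\PP(\D\setminus\D_\infty)\le3\de_0\le\eps^\alpha$.
\end{lemma}

\subsection{Passage to the limit}
Fix $\rho\in\D_\infty$. The construction provides a basis $(e_a)$ of $\Hc$, and $\om_a^\nu\to\om_a$ by \eqref{incr}. The operators $T_\nu-1$ act on disjoint families of blocks. By \eqref{T}, the products $T^\nu=T_0\cdots T_{\nu-1}$ and their inverses are $1+O(\de_0^{1/2})$ in $\M$, and they converge in $\Lc(Y_s)$. By \eqref{incr},
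$$\|T^{\nu+1}v^*_{\nu+1}-T^\nu v_\nu^*\|_{s+1}\le C\de_\nu^3.$$
Hence $v^*_\nu$ converges in $Y_s$ to a point $v^\infty$ with $\|v^\infty-v^0\|_{s+1}\le C\de_0^{1/2}$.

Let $x_\nu(\theta)$ be the point \eqref{torus} of the $\nu$-th system. It converges in $Y_s$, uniformly in $\theta\in\T^\N$, to the point $x_\infty(\theta)$ with coordinates $e^{\pm i\theta_a}v^\infty_{a,\pm}$.

The $\nu$-th change of variables sends $x_{\nu+1}(\theta)$ to a point whose variables differ from those of $x_\nu(\theta)$ by at most $C\de_\nu^3$ times the radii \eqref{rad}. For $z$ and $y$ this follows from Proposition \ref{NF} and \eqref{shift}. For $\zeta$, the point is bounded in $Y_s$, so that $\|\zeta\|_{s_0}\le CN_\nu^{-\tau}\le\de_\nu^3\mu_\nu$. By Lemma \ref{series}(iii) and (S5), the operators $B_\nu(\theta)=\Psi_\nu(x_\nu(\theta))(T^\nu)^{-1}$ therefore satisfy
$$B_0=1,\qquad B_{\nu+1}=(B_\nu+O(\de_\nu^2))(1+O(\de_\nu^3)),$$
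with errors in $\M$. So $B_\nu$ converges uniformly to $B_\infty=1+O(\de_0^2)$, and
$$U_\nu=\Theta_\nu\circ x_\nu=B_\nu T^\nu x_\nu\longrightarrow U_\infty=B_\infty T^\infty x_\infty$$
uniformly in $Y_s$. The limit is continuous and physical. We let $U$ be its first component multiplied by $\eps$. The bounds above give (ii), with the error $C\eps\de_0^{1/2}\le\eps^{1+\alpha}$.

The point $v_\nu^*$ differs from $x_\nu(0)$ only in the variable $\zeta$. As before,
$$v^0=\Psi_\nu(v_\nu^*)v_\nu^*=(B_\nu(0)T^\nu+O(\de_\nu^2))v_\nu^*,$$
and so $U_\infty(0)=v^0$.

Finally, the curve $x_\nu(\theta+t\om^\nu)$ solves $\dot x=i\Omega_\nu x$. By \eqref{conj}, the function $U_\nu(\theta+t\om^\nu)$ solves \eqref{M0} up to the error
$$-i\Psi_\nu(\Gamma_\nu+P_\nu)x_\nu-i(\partial_{\Gamma_\nu+P_\nu}\Psi_\nu)x_\nu.$$
By Lemmas \ref{series} and \ref{field} and by \eqref{conv}, this error is at most $\de_\nu^3$ in $Y_s$. As $U_\infty$ is continuous on the compact group $\T^\N$, these functions converge in $Y_s$ to $U_\infty(\theta+t\om)$, locally uniformly in $t$. We pass to the limit in the integrated equation, in $Y_{s-1}$. The solution in $C(\R,Y_s)$ is unique, since the nonlinearity is locally Lipschitz on $Y_s$. This proves (i).

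\subsection{The dimension of the torus and end of the proof}
We begin with a remark. Let $h_\nu$ be complex functions defined on the balls of the cells of $\D_\nu$, for large $\nu$, with $|h_{\nu+1}-h_\nu|\le C\de_\nu^3$. On $\D_\infty$, denote by $h$ and $h'$ the limits of $h_\nu$ and $Dh_\nu$. Then
\begin{equation}\label{null}
\PP\{\rho\in\D_\infty:h=0\text{ and }h'[\xi]\ne0\text{ for some $\xi$ of finite rank}\}=0.
\end{equation}
Indeed, by taking real and imaginary parts and a countable union, we may assume that $h$ is real, that $\xi$ corresponds to a single entry of $\rho$, and that $|h'[\xi]|\ge c>0$. For large $\nu$, on each $\de_\nu$-cell meeting this set, $Dh_\nu[\xi]$ has modulus at least $c/2$. On the set itself, $h_\nu=O(\de_\nu^3)$. So the set fills a proportion $O(\de_\nu^2)$ of the cell, and we let $\nu\to\infty$.

\smallskip\noindent\emph{Rational independence.} Apply \eqref{null} to $h_\nu=k\cdot\om^\nu$, where $k\ne0$ has finite support. The Lipschitz bound in (S1) is uniform in $\nu$, so the first inequality in \eqref{trans} holds for $h'$, with $\xi$ built at the point $\rho$. Hence $k\cdot\om\ne0$ almost everywhere on $\D_\infty$.

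\smallskip\noindent\emph{All modes are excited.} Assume the hypothesis of (iii). Fix a mode $a$, put $j=w_a$, and consider the step at which this block is opened. The coordinate $(a,+)$ of the opened marked point is
$$z^*=\langle G_j^{1/2}v_j^*,e_a(\rho)\rangle,$$
where $v_j^*$ is the component in $E_j\times\{0\}$ of the marked point before the opening. Let $b_i=\eps^{-1}\Pi_ju_i$ for $i=0,1$. By hypothesis,
$$n_j:=j^{1/2}\|b_0\|+j^{-1/2}\|b_1\|\ge\de_0^{1/4}j^{-s-1}.$$
By (S3) and Lemma \ref{symm},
$$G_j^{1/2}v^*_j=H_j^{1/2}b_0-iH_j^{-1/2}b_1+O(\de_0^{1/4}n_j)\quad\text{in }C^1.$$
Hence $z^*=\langle b+O(\de_0^{1/4}n_j),e_a(\rho)\rangle$, where $b=\om_a^{1/2}b_0-i\om_a^{-1/2}b_1$ has norm comparable to $n_j$. Here $\om_a$ is the eigenvalue of $H_j$.

Given a real unit vector $e\in E_j$ orthogonal to $e_a(\rho)$, put $e'=(\om_a-H_j)e$. Choose $\xi$ in the block $j$ such that
$$DH_j[\xi]=e'\otimes e_a(\rho)+e_a(\rho)\otimes e'.$$
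Since $\|e'\|\le C/j$, we have $\|\xi\|\le C$. In this direction the derivative of $\om_a$ is $0$ and that of $e_a(\rho)$ is $e$. Thus $Dz^*[\xi]=\langle b,e\rangle+O(\de_0^{1/4}n_j)$.

It follows that, at every $\rho$, either $z^*$ or one of these derivatives has modulus at least $n_j/C$. By \eqref{incr}, all the later corrections of this coordinate add up to $O(\de_0^3j^{-s-1})$ in $C^{1,1}$, so the alternative persists in the limit. By \eqref{null}, $v^\infty_{a,+}\ne0$ almost everywhere on $\D_\infty$. We define $\D'$ by removing from $\D_\infty$ the countably many null sets found in this subsection.

\smallskip\noindent\emph{Injectivity.} By Lemma \ref{series}(iii), the map $\Phi-\mathrm{id}$ of Proposition \ref{NF} is $\frac12$-Lipschitz on the polydisc of radii $(1-\sigma/4)R'$, for the norm $\max_i\|x_i\|/R_i$. Hence each $\Theta_\nu:\Oc_\nu\to Y_{s_0}$ has a Lipschitz inverse on its image.

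For $\nu'>\nu$, write $U_{\nu'}=\Theta_\nu\circ V_{\nu'}$, where $V_{\nu'}(\theta)\in\Oc_\nu$ is the image of $x_{\nu'}(\theta)$ by the intermediate changes of variables. If $w_a<N_\nu$, these changes move the coordinate $z_{a,+}$ by at most $C\de_\nu^3\varrho_a$ in total. Suppose that $U(\theta)=U(\theta')$. Then $V_{\nu'}(\theta)-V_{\nu'}(\theta')\to0$ as $\nu'\to\infty$, and therefore
$$|e^{i\theta_a}-e^{i\theta_a'}|\,|v^\infty_{a,+}|\le C\de_\nu^3\varrho_a.$$
Letting $\nu\to\infty$ gives $\theta_a=\theta_a'$ for every $a$. This proves (iii), and Theorem \ref{main}. \qed

\appendix
\section{Two measure estimates.}

\begin{lemma}\label{level}
Let $K\subset\R^n$ be a box with sides at least $l$, let $\xi\in\R^n$, and let $F$ be continuous on $K$. Assume that $F(x+t\xi)-F(x)\ge t$ whenever $t\ge0$ and both points are in $K$. Then $\{|F|\le\gamma\}$ fills a proportion at most $2\gamma l^{-1}\sum_i|\xi_i|$ of $K$.
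\end{lemma}

\begin{proof}
Write a point of $K$ as $x+t\xi$, where $x$ lies on a face through which $\xi$ enters $K$. The entry face orthogonal to the $i$-th axis has area at most $|K|/l$, and the Jacobian there is $|\xi_i|$. For fixed $x$, the relevant values of $t$ lie in an interval of length $2\gamma$.
\end{proof}

\begin{lemma}\label{gaps}
Let $K$ be a cube of side $l\le1$ in the space of real symmetric $n\times n$ matrices, the coordinates being the entries on and above the diagonal. Let $H$ be a $C^{1,1}$ map from a neighborhood of $K$ to the same space. Assume that $\|DH\|$, $\|(DH)^{-1}\|$ and $\Lip(DH)$ are at most $L$, with $L\geq 1$. Then the set where two eigenvalues of $H$ are at distance at most $\gamma$ fills a proportion at most $c(nL)^c\gamma/l$ of $K$, for an absolute constant $c$.
\end{lemma}

\begin{proof}
We use the Euclidean norm of the coordinates on $K$ and the Hilbert--Schmidt norm on the target. This multiplies $L$ by at most a constant times a fixed power of $n$. Let $\upsilon_1\ge\dots\ge\upsilon_n$ be the eigenvalues and $f_i=\upsilon_1+\dots+\upsilon_i$. The number $f_i(H)$ is the maximum of $\operatorname{tr}(\pi H)$ over the orthogonal projections $\pi$ of rank $i$. Hence, for $x_0\in K$, the function
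$$F(x)=f_i(H(x))+\tfrac12\sqrt n\,L\,|x-x_0|^2$$
is convex, being a supremum of convex functions. Also $\Lip F\le2n^{3/2}L$.

Since $H$ is a local diffeomorphism, at almost every $x$ the spectrum of $H(x)$ is simple and $DH$ is differentiable. At such a point,
$$D^2F[\xi,\xi]\ge D^2f_i[DH\xi,DH\xi].$$
Choose $\xi$ with $DH\xi=(e_i\otimes e_{i+1}+e_{i+1}\otimes e_i)/\sqrt2$, where the $e_i$ are unit eigenvectors of $H(x)$. Then $|\xi|\le L$, and a $2\times2$ computation shows that the right hand side equals $(\upsilon_i-\upsilon_{i+1})^{-1}$. As $D^2F\ge0$, we deduce
$$(\upsilon_i-\upsilon_{i+1})^{-1}\le L^2\operatorname{tr}D^2F\quad\text{almost everywhere}.$$
By convexity along the coordinate lines, the mean over $K$ of each diagonal entry of $D^2F$ is at most $2\Lip(F)/l$. So the mean of $(\upsilon_i-\upsilon_{i+1})^{-1}$ is at most $4n^{7/2}L^3/l$. Apply Markov's inequality and sum over $i$.
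\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} M. Aizenman, S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} 157 (1993).
\bibitem{BDGS} D. Bambusi, J.-M. Delort, B. Gr\'ebert, J. Szeftel, Almost global existence for Hamiltonian semilinear Klein--Gordon equations with small Cauchy data on Zoll manifolds, \emph{Comm. Pure Appl. Math.} 60 (2007).
\bibitem{BGR} J. Bernier, B. Gr\'ebert, T. Robert, Infinite dimensional invariant tori for nonlinear Schr\"odinger equations, arXiv:2412.11845.
\bibitem{BP} J. Bernier, M. Procesi, Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations, arXiv:2610.26044.
\bibitem{BCP} M. Berti, L. Corsi, M. Procesi, An abstract Nash--Moser theorem and quasi-periodic solutions for NLW and NLS on compact Lie groups and homogeneous manifolds, \emph{Comm. Math. Phys.} 334 (2015).
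\bibitem{BDM} R. Bhatia, C. Davis, A. McIntosh, Perturbation of spectral subspaces and solution of linear operator equations, \emph{Linear Algebra Appl.} 52/53 (1983).
\bibitem{BCGP} L. Biasco, L. Corsi, G. Gentile, M. Procesi, Asymptotically full measure sets of almost-periodic solutions for the NLS equation, arXiv:2412.02648.
\bibitem{BMP21} L. Biasco, J. E. Massetti, M. Procesi, Almost periodic invariant tori for the NLS on the circle, \emph{Ann. Inst. H. Poincar\'e C} 38 (2021).
\bibitem{BMP23} L. Biasco, J. E. Massetti, M. Procesi, Small amplitude weak almost periodic solutions for the 1d NLS, \emph{Duke Math. J.} 172 (2023).
\bibitem{B96} J. Bourgain, Construction of approximative and almost periodic solutions of perturbed linear Schr\"odinger and wave equations, \emph{Geom. Funct. Anal.} 6 (1996).
\bibitem{B05} J. Bourgain, On invariant tori of full dimension for 1D periodic NLS, \emph{J. Funct. Anal.} 229 (2005).
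\bibitem{CdV} Y. Colin de Verdi\`ere, Sur le spectre des op\'erateurs elliptiques \`a bicaract\'eristiques toutes p\'eriodiques, \emph{Comment. Math. Helv.} 54 (1979).
\bibitem{C} H. Cong, The existence of full dimensional KAM tori for nonlinear Schr\"odinger equation, \emph{Math. Ann.} 390 (2024).
\bibitem{CWW} H. Cong, X. Wu, Y. Wu, The existence of full dimensional tori for $d$-dimensional nonlinear Schr\"odinger equation, arXiv:2106.13160.
\bibitem{CY} H. Cong, X. Yuan, The existence of full dimensional invariant tori for 1-dimensional nonlinear wave equation, \emph{Ann. Inst. H. Poincar\'e C} 38 (2021).
\bibitem{DS} J.-M. Delort, J. Szeftel, Long-time existence for small data nonlinear Klein--Gordon equations on tori and spheres, \emph{Int. Math. Res. Not.} (2004).
\bibitem{EK} L. H. Eliasson, S. B. Kuksin, KAM for the nonlinear Schr\"odinger equation, \emph{Ann. of Math.} 172 (2010).
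\bibitem{GP} B. Gr\'ebert, E. Paturel, KAM for the Klein Gordon equation on $\Sp^d$, \emph{Boll. Unione Mat. Ital.} 9 (2016).
\bibitem{Ko} H. Koch, A renormalization group for Hamiltonians, with applications to KAM tori, \emph{Ergodic Theory Dynam. Systems} 19 (1999).
\bibitem{K} S. B. Kuksin, Fifteen years of KAM for PDE, \emph{Amer. Math. Soc. Transl. Ser. 2} 212 (2004).
\bibitem{M} Y. Meyer, Remarques sur un th\'eor\`eme de J.-M. Bony, \emph{Rend. Circ. Mat. Palermo} (2), suppl. 1 (1981).
\bibitem{P} J. P\"oschel, On the construction of almost periodic solutions for a nonlinear Schr\"odinger equation, \emph{Ergodic Theory Dynam. Systems} 22 (2002).
\bibitem{T} M. E. Taylor, \emph{Partial Differential Equations III}, Springer, 1996.
\bibitem{TL} Z. Tong, Y. Li, What is the fate of full-dimensional tori with polynomial decay in nonlinear Schr\"odinger equations?, arXiv:2610.22072.
\bibitem{W} A. Weinstein, Asymptotics of eigenvalue clusters for the Laplacian plus a potential, \emph{Duke Math. J.} 44 (1977).
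\end{thebibliography}

\end{document}
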